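\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[round]{natbib}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\card}[1]{\left|#1\right|}

\title[Graphs determined by the Laplacian spectrum]{Graphs determined by the spectrum of the Laplacian matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every graph on $f$ vertices is an induced subgraph of a graph on $O(f)$ vertices that is determined by its Laplacian spectrum. It follows that $2^{\Theta(n^2)}$ graphs on $n$ vertices are determined by their Laplacian spectrum. Earlier lower bounds were exponential in $n$.
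\end{abstract}

\maketitle

\section{Introduction.}\label{sec:intro}

Let $G$ be a simple graph on $n$ vertices, with adjacency matrix $A(G)$ and degrees $d_v$. Its \emph{Laplacian matrix} is
$$L(G):=\operatorname{diag}(d_v)-A(G),$$
and its \emph{Laplacian spectrum} is the list $0=\lambda_1\le\lambda_2\le\dots\le\lambda_n$ of eigenvalues of $L(G)$. We say that $G$ is \emph{determined by its Laplacian spectrum}, or \emph{DLS}, if every simple graph with the same list is isomorphic to $G$.

How much of a graph can be recovered from the spectral data of its Laplacian? \citet{iriarte} studied this for the eigenspace of $\lambda_n$. He showed that this eigenspace detects the modules of \citet{gallai} and, in a comparability graph, the transitive orientations. Some of this structure survives when the eigenvectors are discarded: the multiplicities of the eigenvalues $0$ and $n$ count the components of $G$ and of its complement. The $2^{n-1}$ threshold graphs, which are built entirely from such decompositions, are DLS by a theorem of \citet{hk}.

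Far more is expected. A central conjecture of spectral graph theory, due to \citet{vdh} (see also \citealp{haemers}), says that almost all of the $2^{(1/2+o(1))n^2}$ graphs on $n$ vertices are determined by their spectrum. It is posed both for the adjacency matrix and for the Laplacian. For the adjacency matrix, \citet{kk} obtained $e^{cn}$ such graphs, by way of a result for the Laplacian, and they regard exponential growth as the limit of purely combinatorial techniques. For either matrix, the best earlier lower bounds known to us have the form $2^{O(n)}$.

This article obtains the correct order of magnitude of the exponent for the Laplacian:
\begin{center}
\emph{at least $2^{cn^2}$ graphs on $n$ vertices are DLS.}
\end{center}
We deduce this from a stronger fact. Every graph is an induced subgraph of a DLS graph that is larger only by a constant factor. Our constant $c$ is small, and the conjecture itself is not proved here.

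Our graphs consist of a dense \emph{core} and a bounded number of long pendant paths, the \emph{tails}. The proof has three parts. First, the large eigenvalues single out a set of vertices in any graph with the same spectrum, much as the top eigenspace singles out modules in \citet{iriarte}. The matrix-tree theorem then forces the remaining vertices to form tails. Second, tails of very different lengths spread several polynomials attached to the core over disjoint ranges of coefficients of one polynomial. Thus a single spectrum reveals the resolvent of the core at the vertices that carry the tails. Third, this information determines the core whenever those vertices generate the integer lattice under the Laplacian, and we show that any graph can be placed inside a core with boundedly many generators.

Several ingredients have precedents. \citet{kk} also use spectral moments and the matrix-tree theorem to force the shape of a cospectral graph. The orthogonal matrix that compares two sets of walk vectors comes from \citet{wx} and \citet{godsil}. Our cores use the $2$-lifts of \citet{bl}. We expose a random symmetric matrix one row and column at a time as in \citet{ctv}, and we keep a short list of dangerous primes as in \citet{nw}. The anti-concentration estimates are variants of those of \citet{halasz}, \citet{odlyzko} and \citet{fjz}. All that we need from these works is proved below.

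Section~\ref{sec:bd} collects the background. Section~\ref{sec:main} is devoted to a stepwise proof of the main result, Theorem~\ref{theo:main}. Along the way we obtain Theorem~\ref{theo:crit}, a deterministic criterion for being DLS. Section~\ref{sec:count} derives the count.

\section{Background and definitions.}\label{sec:bd}

\subsection{Linear algebra.}

We write $[k]=\{1,\dots,k\}$. The standard basis vectors are $e_v$, and $e_U:=\sum_{v\in U}e_v$. The principal submatrix of $S$ on a set $U$ is $S[U]$. For real symmetric matrices, $S\preceq S'$ means that $S'-S$ is positive semidefinite.

Eigenvalues are listed in increasing order. We use two standard consequences of the min-max principle. If $S\preceq S'$, then the $i$-th eigenvalue of $S$ is at most that of $S'$. The $i$-th eigenvalue of $S$ is also at most the $i$-th eigenvalue of any compression of $S$ to a subspace (\emph{interlacing}).

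\subsection{Generating sets.}

\begin{defn}
Let $S$ be a symmetric integer matrix indexed by a set $V$. A subset $R\subseteq V$ \emph{generates} $S$ if the vectors $S^ie_r$, for $r\in R$ and $i\ge0$, span $\Z^V$ over $\Z$.
\end{defn}

\begin{lem}\label{lem:pbh}
For a prime $p$, the vectors $S^ie_r$ with $r\in R$ and $0\le i<\card V$ span $\F_p^V$ if and only if no eigenvector of $S$ over $\Fb_p$ vanishes on $R$. If this holds for every prime, then $R$ generates $S$.
\end{lem}
\begin{proof}
By symmetry of $S$ and the Cayley--Hamilton theorem, the annihilator of these vectors in $\Fb_p^V$ is the largest $S$-invariant subspace that vanishes on $R$. It is non-zero exactly when it contains an eigenvector. Finally, a subgroup of $\Z^V$ that maps onto $\F_p^V$ for every $p$ equals $\Z^V$.
\end{proof}

\begin{lem}\label{lem:path}
Let $S$ be a $j\times j$ matrix over a field, $j\ge2$, and let $c\ne0$. Suppose that $S_{uv}=0$ for $|u-v|=1$ and $S_{uv}=c$ for $|u-v|\ge2$. Then no eigenvector of $S$ vanishes on the last two coordinates.
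\end{lem}
\begin{proof}
Let $Sw=\alpha w$ and $w_{j-1}=w_j=0$. Row $j$ gives $\sum_u w_u=0$. For $1<u<j$, row $u$ then reads $(S_{uu}-c-\alpha)w_u=c(w_{u-1}+w_{u+1})$. Descending induction gives $w=0$.
\end{proof}

\subsection{Spectral theory of the Laplacian.}

Let $\tau(G)$ be the number of spanning trees of $G$, and let $\overline G$ be the complement of $G$. The following facts are standard; see \citet{bh}.

\begin{lem}\label{lem:basic}
Let $G$ be a graph on $n$ vertices. Parallel edges are allowed, except in Part~{\bf 2}.
\begin{itemize}
\item[{\bf 1.}] $x^{\mathsf T}L(G)x=\sum_{\{u,v\}\in E(G)}(x_u-x_v)^2\le2\sum_vd_vx_v^2$. Also, $\lambda_2>0$ if and only if $G$ is connected.
\item[{\bf 2.}] $L(G)+L(\overline G)=nI-J$, where $J$ is the all-ones matrix.
\item[{\bf 3.}] $\lambda_2\cdots\lambda_n=n\,\tau(G)$, and every principal minor of $L(G)$ of order $n-1$ equals $\tau(G)$.
\item[{\bf 4.}] If $G$ is connected, adding an edge $\{u,v\}$ multiplies $\tau(G)$ by at least $1+1/d_v$, where $d_v$ is the degree before the addition.
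\end{itemize}
\end{lem}

In Part~{\bf 4}, the exact factor is one plus the effective resistance, which is the maximum of $(x_u-x_v)^2/x^{\mathsf T}L(G)x$ over non-constant $x$. The bound follows by taking $x=e_v$.

\section{Graphs determined by their Laplacian spectrum.}\label{sec:main}

This section proves the following theorem.

\begin{theo}\label{theo:main}
There is an absolute constant $A$ with the following property. For every graph $F$ on $f\ge1$ vertices and every $n\ge Af$, some connected DLS graph on $n$ vertices contains $F$ as an induced subgraph.
\end{theo}

We begin with the shape of the graphs.

\begin{defn}\label{defn:tailed}
Let $X$ be a graph on $N$ vertices such that $\overline X$ has maximum degree at most $N/10$, and let $r_1,\dots,r_C$ be distinct vertices of $X$, with $C\ge1$. Attach at each $r_i$ a pendant path with $\ell_i$ new vertices, and put $\ell:=\ell_1+\dots+\ell_C$ and $n:=N+\ell$. The resulting graph $G$ is \emph{$(C,B)$-tailed}, with \emph{core} $X$ and \emph{roots} $r_i$, if:
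$$\ell_i\ge5N+\ell_1+\dots+\ell_{i-1}\quad\text{for all }i\in[C],\qquad\text{and}\qquad n\le BN.$$
\end{defn}

Through Theorem~\ref{theo:crit}, $C$ and $B$ are fixed, $N$ is sufficiently large in terms of them, and implied constants depend only on them. The graph $G$ is $(C,B)$-tailed, with spectrum $\lambda_1\le\dots\le\lambda_n$, and $G'$ is any simple graph with the same spectrum. We put $L':=L(G')$ and $g:=4N/5$.

\begin{lem}\label{lem:gap}
We have $\lambda_2>0$, $\lambda_{\ell+1}\le4$ and $\lambda_{\ell+2}\ge g$. In particular, $G'$ is connected.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:basic} Parts {\bf 1} and {\bf 2}, the second eigenvalue of $L(X)$ is at least $N-2N/10=g$. So $X$ and $G$ are connected, and $L(G)\succeq L(X)\oplus0$ gives $\lambda_{\ell+2}\ge g$.

The vectors that are constant on the core form a space of dimension $\ell+1$. If such a vector $x$ has value $\xi$ on the core, then
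$$x^{\mathsf T}L(G)x\le2C\xi^2+4\sum_{v\notin V(X)}x_v^2\le4\|x\|^2.$$
Hence $\lambda_{\ell+1}\le4$.
\end{proof}

This gap is enough to split the vertices of $G'$ into two classes. Let $T$ be the set of vertices of $G'$ of degree at most $4$, and let $H$ be the set of all others. Let $b$ be the number of edges between $T$ and $H$, and let $b_v$ be the number of these edges at a vertex $v$. Note that $b\le4n=O(N)$. Finally, put $M:=L'[T]$.

\begin{lem}\label{lem:split}
The following are true:
\begin{itemize}
\item[{\bf i.}] $\card T=\ell$ and $\card H=N$. Every vertex of $H$ has degree greater than $g-2$, and the second eigenvalue of $L'[H]$ is at least $N/25$.
\item[{\bf ii.}] For $s\in\{1,2\}$, we have $\tr M^s=\sum_{i\le\ell+1}\lambda_i^s+O(b/N)$.
\end{itemize}
\end{lem}
\begin{proof}
\emph{Step 1: The degrees.}
By Lemma~\ref{lem:gap}, $(L'-4I)(L'-gI)\succeq0$. The diagonal entry of this matrix at a vertex of degree $d$ is $(d-4)(d-g)+d$. This convex function of $d$ equals $10-g<0$ at both $d=5$ and $d=g-2$. So every degree is at most $4$ or greater than $g-2$.

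\emph{Step 2: The sizes.}
Since $M\preceq8I$, interlacing gives $\card T\le\ell+1$, that is, $\card H\ge N-1$.

The graphs $G$ and $G'$ have the same number of edges, which is at most $N^2/2+\ell$. The squares of the eigenvalues of $A(G'[H])$ therefore sum to at most $N^2+2\ell$, so the second largest of these eigenvalues is at most $3N/4$. Hence the second eigenvalue of $L'[H]$ is at least $g-2-3N/4\ge N/25$. By interlacing, $L'$ has at least $\card H-1$ eigenvalues greater than $4$. It has exactly $N-1$ of them, so $\card H\le N$.

Let $W$ be the span of $e_H$ and the $e_v$ with $v\in T$. If $x\in W$ has value $\xi$ on $H$, then
$$x^{\mathsf T}L'x\le8\sum_{v\in T}x_v^2+2b\xi^2\le\kappa\|x\|^2,\qquad\kappa:=\max\{8,2b/\card H\}=O(1).$$
As $\kappa<g$, we get $\card T+1=\dim W\le\ell+1$. Together with $\card H\le N$, this proves {\bf i}.

\emph{Step 3: The moments.}
Let $\widetilde L$ be the compression of $L'$ to $W$. Let $\nu_1\le\dots\le\nu_{\ell+1}\le\kappa$ be its eigenvalues, with orthonormal eigenvectors $w_i$. Write $L'w_i=\nu_iw_i+y_i$ with $y_i\perp W$. Vectors orthogonal to $W$ are supported on $H$. Computing the Frobenius norm in the orthonormal basis formed by the $e_v$, $v\in T$, and $e_H/\sqrt N$, we find:
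$$\sum_i\|y_i\|^2\le\sum_{v\in T}b_v+\frac1N\sum_{u\in H}b_u^2\le b+\frac{b^2}N=O(b).$$
Let $x_1,\dots,x_n$ be orthonormal eigenvectors of $L'$. For $a\ge\ell+2$ we have $\langle x_a,w_i\rangle=\langle x_a,y_i\rangle/(\lambda_a-\nu_i)$, and $\lambda_a/(\lambda_a-\nu_i)^2\le4/g$. Therefore:
$$\sum_i\nu_i=\sum_{a,i}\lambda_a\langle x_a,w_i\rangle^2\le\sum_{a\le\ell+1}\lambda_a+\frac4g\sum_i\|y_i\|^2=\sum_{a\le\ell+1}\lambda_a+O(b/N).$$
Since $\lambda_i\le\nu_i\le\kappa$, it follows that $\sum_{i\le\ell+1}(\nu_i^s-\lambda_i^s)=O(b/N)$ for $s=1,2$. In the basis above,
$$\tr\widetilde L=\tr M+\frac bN,\qquad\tr\widetilde L^2=\tr M^2+\frac2N\sum_{v\in T}b_v^2+\frac{b^2}{N^2}.$$
Now $b_v\le4$ on $T$ and $b=O(N)$, so {\bf ii} follows.
\end{proof}

The lemma applies to $G$ itself. There, $T$ is the union of the tails and $b=C$. Write $M_0$ for the corresponding matrix $M$. Then $\tr M_0=2\ell-C$, and:
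\begin{equation}\label{eq:moments}
\tr M^s=\tr M_0^s+O\big((b+1)/N\big),\qquad s=1,2.
\end{equation}

The matrix $M_0$ has one tridiagonal block for each tail. Substitute $x=2-z-z^{-1}$. For a tail with $m$ vertices, the determinant of its block in $M_0-xI$ is
\begin{equation}\label{eq:tail}
\Delta_m=z^{-m}\,\frac{1+z^{2m+1}}{1+z}.
\end{equation}
Indeed, $\Delta_0=1$, $\Delta_1=z+z^{-1}-1$ and $\Delta_m=(z+z^{-1})\Delta_{m-1}-\Delta_{m-2}$.

\begin{prop}\label{prop:tails}
The graph $G'$ is obtained from $X':=G'[H]$ by attaching exactly $C$ pendant paths, at vertices that are not necessarily distinct.
\end{prop}
\begin{proof}
Let $\Gamma$ be the connected multigraph obtained from $G'$ by contracting $H$ to one vertex and deleting loops. Then $\tau(\Gamma)=\det M$. If $T$ spans $e(T)$ edges, the cycle rank of $\Gamma$ is $\rho=e(T)+b-\ell$. Since $\tr M=2e(T)+b$, we have:
\begin{equation}\label{eq:rho}
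2\rho=b+\tr M-2\ell.
\end{equation}

\emph{Step 1: $b=O(N^{2/3})$.}
Build $\Gamma$ from a spanning tree by adding $\rho$ edges. Each added edge has an end in $T$, whose degree is at most $3$ before the addition. So $\det M\ge(4/3)^\rho$ by Lemma~\ref{lem:basic} Part {\bf 4}.

Let $\mu_i$ and $\mu_i^0$ be the eigenvalues of $M$ and $M_0$. Interlacing gives $\lambda_i\le\mu_i$ and $\lambda_i\le\mu_i^0$ for $i\le\ell$. Lemma~\ref{lem:split}.{\bf ii} gives $\sum_{i\le\ell}(\mu_i-\lambda_i)=O(1)$. Hence, for $\varepsilon>0$:
$$\log\det M\le\sum_{i\le\ell}\log(\mu_i+\varepsilon)\le\sum_{i\le\ell}\log(\lambda_i+\varepsilon)+O(1/\varepsilon)\le\log\det(M_0+\varepsilon I)+O(1/\varepsilon).$$
Choose $z\in(0,1)$ with $z+z^{-1}=2+\varepsilon$, so that $\log(1/z)\le\sqrt\varepsilon$. By \eqref{eq:tail}, $\det(M_0+\varepsilon I)\le z^{-\ell}\le e^{\ell\sqrt\varepsilon}$. Taking $\varepsilon=N^{-2/3}$ gives $\rho=O(N^{2/3})$. By \eqref{eq:moments} and \eqref{eq:rho}, $b=2\rho+O(1)$, and the claim follows.

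\emph{Step 2: $\Gamma$ is a tree.}
Let $\theta_1\le\dots\le\theta_N$ be the eigenvalues of $L(X')=L'[H]-\operatorname{diag}(b_u)$. Then $\theta_2\ge N/25-b\ge N/30$. From $L'\succeq L(X')\oplus0$ we get $\lambda_{\ell+i}\ge\theta_i$ for $2\le i\le N$. Moreover, $\tr L'=\tr L(X')+b+\tr M$, so Lemma~\ref{lem:split}.{\bf ii} gives $\sum_{i\ge2}(\lambda_{\ell+i}-\theta_i)=O(b)$. Thus:
$$\prod_{i=2}^N\lambda_{\ell+i}\le e^{O(b/N)}\prod_{i=2}^N\theta_i=e^{O(b/N)}N\tau(X').$$
A spanning tree of $X'$ and a spanning tree of $\Gamma$ combine to a spanning tree of $G'$, so $\tau(G')\ge\tau(X')\tau(\Gamma)$. By Lemma~\ref{lem:basic} Part {\bf 3}:
$$\prod_{i=2}^{\ell+1}\lambda_i\ge e^{-O(b/N)}\,\frac nN\,\tau(\Gamma).$$
We bound the same product from above using $G$. We have $\tau(G)=\tau(X)$, and $L(G)\succeq L(X)\oplus0$ gives $\prod_{i=2}^N\lambda_{\ell+i}\ge N\tau(X)$. Hence $\prod_{i=2}^{\ell+1}\lambda_i\le n/N$. Comparing the two bounds and using Step~1, we get $\tau(\Gamma)\le e^{O(b/N)}<2$. So $\rho=0$.

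\emph{Step 3: The pendant trees are paths.}
The error in \eqref{eq:moments} is now less than $1$, and the traces are integers. So $\tr M^s=\tr M_0^s$ for $s=1,2$. Then \eqref{eq:rho} gives $b=C$, and $e(T)=\ell-C$, just as in $G$. Since
$$\tr M=\sum_{v\in T}d_v,\qquad\tr M^2=\sum_{v\in T}d_v^2+2e(T),$$
the sum $\sum_{v\in T}(d_v-1)(d_v-2)$ is the same in $G'$ as in $G$, where it is zero. Its terms are non-negative, so all degrees in $T$ are $1$ or $2$. The tree $\Gamma$ thus consists of $C$ paths that leave the contracted vertex.
\end{proof}

Let the paths of $G'$ have $\ell'_1\le\dots\le\ell'_C$ vertices, and let them be attached at $r'_1,\dots,r'_C\in H$. We next extract information about the core from the characteristic polynomial.

\begin{prop}\label{prop:resolvent}
For all $i,j\in[C]$ and $s\ge0$, we have $\ell'_i=\ell_i$ and:
$$e_{r_i}^{\mathsf T}L(X)^se_{r_j}=e_{r'_i}^{\mathsf T}L(X')^se_{r'_j}.$$
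\end{prop}
\begin{proof}
\emph{Step 1: An expansion.}
Keep $x=2-z-z^{-1}$, and define:
$$\Psi(t_1,\dots,t_C):=\det\Big(L(X)-xI+\sum_it_i\,e_{r_i}e_{r_i}^{\mathsf T}\Big).$$
This polynomial is affine in each $t_i$. For $K\subseteq[C]$, let $\Phi_K$ be its value when $t_i=1-z^{-1}$ for $i\in K$ and $t_i=1-z$ for $i\notin K$. Then $\Phi_K$ is a Laurent polynomial in $z$, with exponents in $[-N,N]$. Put $a_i:=2\ell_i+1$ and $a_K:=\sum_{i\in K}a_i$.

Eliminating the tails by a Schur complement gives $\det(L(G)-xI)=\Psi(t)\prod_i\Delta_{\ell_i}$, where, by \eqref{eq:tail}:
$$t_i=1-\frac{\Delta_{\ell_i-1}}{\Delta_{\ell_i}}=\frac{(1-z)+z^{a_i}(1-z^{-1})}{1+z^{a_i}}.$$
As $\Psi$ is affine in each variable, $z^\ell(1+z)^C\det(L(G)-xI)=\sum_Kz^{a_K}\Phi_K$. The same computation holds for $G'$, even if some of its roots coincide. Marking its objects with primes, we obtain:
\begin{equation}\label{eq:blocks}
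\sum_{K\subseteq[C]}z^{a_K}\Phi_K=\sum_{K\subseteq[C]}z^{a'_K}\Phi'_K.
\end{equation}

\emph{Step 2: Lowest terms.}
Let $z\to0$ in the matrix that defines $\Phi_K$. Its diagonal entries are $z^{-1}+O(1)$, except at the roots $r_i$ with $i\in K$, where they tend to $d_{r_i}-2$. Here degrees are taken in $G$. So the coefficient of $z^{-N+\card K}$ in $\Phi_K$ is the principal minor of $L(G)-2I$ on those roots, and there are no lower terms. The minor is non-zero by strict diagonal dominance. Hence $\Phi_K\ne0$.

In the same way, the lowest term of $\Phi'_{\{i\}}$ is $(d_{r'_i}-2)z^{-N+1}$, with the degree taken in $G'$. Its coefficient is non-zero by Lemma~\ref{lem:split}.{\bf i}.

\emph{Step 3: Matching the two sides.}
By Definition~\ref{defn:tailed}, the $2^C$ numbers $a_K$ are more than $9N$ apart. So the summands on the left of \eqref{eq:blocks} cannot cancel, and for each $K$ there is a set $K'$ with $|a'_{K'}-a_K|\le2N$. The map $K\mapsto K'$ is injective, hence bijective, and it preserves the order of the sums. Comparing the terms of \eqref{eq:blocks} with exponents in $[a_K-3N,a_K+3N]$ gives:
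$$z^{a_K}\Phi_K=z^{a'_{K'}}\Phi'_{K'}.$$

Suppose inductively that $a'_j=a_j$ for all $j<i$. Then $K'=K$ for $K\subseteq[i-1]$. Among the other subsets, $\{i\}$ has the least sum in both families, so $\{i\}'=\{i\}$. Both $\Phi_{\{i\}}$ and $\Phi'_{\{i\}}$ have lowest exponent $-N+1$, and therefore $a'_i=a_i$. We conclude that $\ell'_i=\ell_i$ for all $i$, and that $\Phi_K=\Phi'_K$ for all $K$.

\emph{Step 4: The resolvent.}
The polynomials $\Psi$ and $\Psi'$ over $\Q(z)$ are affine in each variable and agree on $\{1-z,1-z^{-1}\}^C$. So they are equal. Let $\gamma_{ij}:=e_{r_i}^{\mathsf T}(L(X)-xI)^{-1}e_{r_j}$. After division by $\Psi(0)$, the coefficients of $t_i$ and $t_it_j$ in $\Psi$ are $\gamma_{ii}$ and $\gamma_{ii}\gamma_{jj}-\gamma_{ij}^2$. Hence $\gamma_{ii}=\gamma'_{ii}$ and $\gamma_{ij}^2=(\gamma'_{ij})^2$.

For $x<0$, the matrix
$$(L(X)-xI)^{-1}=\sum_{s\ge0}(N-x)^{-s-1}(NI-L(X))^s$$
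has non-negative entries, and the same is true for $X'$. So $\gamma_{ij}=\gamma'_{ij}$ for all $x<0$. Expanding in powers of $1/x$ finishes the proof.
\end{proof}

\begin{theo}\label{theo:crit}
Let $G$ be a $(C,B)$-tailed graph whose core $X$ is sufficiently large in terms of $C$ and $B$. If the roots generate $L(X)$, then $G$ is DLS.
\end{theo}
\begin{proof}
By Proposition~\ref{prop:resolvent}, the families of vectors $L(X)^se_{r_i}$ and $L(X')^se_{r'_i}$ have the same Gram matrix. The first family spans $\R^N$. So there is an orthogonal $N\times N$ matrix $Q$ that maps it to the second, and $QL(X)=L(X')Q$.

The first family spans $\Z^N$ over $\Z$, and the second consists of integer vectors. Hence $Q$ has integer entries, and is a signed permutation matrix. Its permutation $\pi$ satisfies $|L(X')_{\pi(u)\pi(v)}|=|L(X)_{uv}|$ and $\pi(r_i)=r'_i$. Thus $\pi$ is an isomorphism of the cores that matches the roots. Since $\ell_i=\ell'_i$, it extends to an isomorphism from $G$ to $G'$.
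\end{proof}

It remains to place an arbitrary graph inside a core with boundedly many generators. We first solve a version of this problem for matrices. From here on, all constants are absolute.

\begin{defn}
A \emph{sign matrix} is a symmetric matrix $S$ indexed by $[k]$ such that $S_{11}=1$, the other diagonal entries are $0$, $S_{uv}=0$ for $|u-v|=1$, and $S_{uv}=\pm1$ for $|u-v|\ge2$. We write $S_j:=S[\{1,\dots,j\}]$, and we let $P_j$ be the set of multiples of $100$ in $[j]$.
\end{defn}

\begin{prop}\label{prop:gen}
There are constants $C_0\ge2$ and $k_0$ such that the following holds for $k\ge k_0$. Prescribe the signs $S_{uv}$ arbitrarily for distinct $u,v\in P_k$. Then the other signs can be chosen so that, for every prime $p$, no eigenvector of $S$ over $\Fb_p$ vanishes on the last $C_0$ coordinates.
\end{prop}

We will choose the other signs independently and uniformly at random. Three lemmas prepare the proof. Call a pair $(p,\alpha)$, with $p$ prime and $\alpha\in\Fb_p$, \emph{exceptional} for $S_j$ if some $\alpha$-eigenvector of $S_j$ vanishes on the last two coordinates. This is the case whenever the eigenspace has dimension at least $3$.

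\begin{lem}\label{lem:exc}
For $j\ge2$, the matrix $S_j$ has at most $j^4$ exceptional pairs, and in each of them $p$ is odd.
\end{lem}
\begin{proof}
Modulo $2$, the matrix $S_j$ satisfies the hypothesis of Lemma~\ref{lem:path}. By Lemma~\ref{lem:pbh}, the matrix with columns $S_j^ie_{j-1}$ and $S_j^ie_j$, $0\le i<j$, has an odd $j\times j$ minor $\delta$. By the same lemma, $p$ divides $\delta$ for every exceptional pair. Since $\|S_j\|\le j$, Hadamard's inequality gives $|\delta|\le j^{j^2}$. So there are at most $j^3$ such primes, each with at most $j$ eigenvalues.
\end{proof}

Call $S_j$ \emph{spreading} if the following holds for every odd prime $p$ and every set $U$ with $P_j\subseteq U\subseteq[j]$ and $\card{U\setminus P_j}\le\sqrt j$: there is no non-zero $w\in\F_p^j$ such that both $w$ and $S_jw$ are supported in $U$.

\begin{lem}\label{lem:spread}
For large $j$, the probability that $S_j$ is not spreading is at most $2^{-j/4}$.
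\end{lem}
\begin{proof}
Fix $U$ as above and put $u:=\card U$, so $u\le j/50$. At least $j-3u\ge0.94j$ indices are at distance at least $2$ from $U$. None of them lies in $P_j$, so the corresponding rows, restricted to the columns in $U$, are independent uniform sign vectors. Take two disjoint groups of $m:=\lfloor0.47j\rfloor$ such rows.

Over a field of characteristic other than $2$, a uniform sign vector lies in a given proper subspace with probability at most $1/2$. If a group fails to span, then at most $u-1$ of its rows enlarge the span of the preceding ones. Over a fixed such field, this has probability at most
$$\binom m{u-1}2^{-(m-u+1)}\le2^{-0.3j},$$
where we used $\binom j{\lfloor j/50\rfloor}\le2^{0.142j}$.

If the first group spans $\Q^U$, it has a non-zero $u\times u$ minor of absolute value at most $u!$. It then spans $\F_p^U$ for all but at most $j^2$ primes. For the odd primes among these we use the second group. So, with probability at least $1-(1+j^2)2^{-0.3j}$, the rows outside $U$ span $\F_p^U$ for every odd $p$. This is the required property for $U$. There are at most $(j+1)^{\sqrt j}$ choices of $U$, and a union bound completes the proof.
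\end{proof}

Below, $y\perp K$ means that $\sum_vy_vw_v=0$ for all $w\in K$.

\begin{lem}\label{lem:anti}
Let $j$ be large and let $S_j$ be spreading. Let $p$ be odd, let $\alpha\in\Fb_p$, and write $\F_q=\F_p(\alpha)$. Let $K\subseteq\F_q^j$ be a subspace of $\ker(S_j-\alpha I)$ of dimension $m\ge1$. Let $y\in\Z^j$ have fixed coordinates in $U_0:=P_j\cup\{j\}$, and independent uniform signs as its other coordinates. Then:
$$\Pr[\,y\perp K\,]\le\max\big\{q^{-m/6},\;j^{-\min\{m/40,\,5\}}\big\}.$$
\end{lem}
\begin{proof}
\emph{Step 1: Descent to $\F_p$.}
Apply the trace $\operatorname{Tr}:\F_q\to\F_p$ coordinatewise, and let $W:=\operatorname{Tr}(K)$. For $w\in K$ we have $S_j^i\operatorname{Tr}(w)=\operatorname{Tr}(\alpha^iw)$. So $W$ is $S_j$-invariant. Also, $\operatorname{Tr}$ is injective on $K$, because the trace form is non-degenerate. Thus $r:=\dim_{\F_p}W$ satisfies $p^r=q^m$. If $y\perp K$, then $y\perp W$.

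Suppose that $U\supseteq P_j$ and $\card{U\setminus P_j}\le\sqrt j$. Let $W_U$ consist of the vectors of $W$ supported in $U$. Since $S_j$ is spreading, it induces an injection $W_U\to W/W_U$. So any complement $W'$ of $W_U$ in $W$ has dimension $r'\ge r/2$.

Call a set of coordinates an \emph{information set} for $W'$ if projection onto it is an isomorphism from $W'$ to $\F_p^{r'}$. Put $h:=\lceil j^{1/4}\rceil$.

\emph{Step 2: The case $hr+1>\sqrt j$.}
Here $r\ge j^{1/4}/2$. Take $U=U_0$. Then $W'$ has an information set disjoint from $U_0$. Given the other coordinates of $y$, at most one choice of signs on this set makes $y\perp W'$. The probability is therefore at most $2^{-r/2}\le j^{-5}$.

\emph{Step 3: The case $hr+1\le\sqrt j$.}
For $l=1,\dots,h$, choose a set $I_l\subseteq[j]\setminus U_{l-1}$ of at most $r$ coordinates that spans, as a set of linear forms on $W$, all the coordinates outside $U_{l-1}$. Put $U_l:=U_{l-1}\cup I_l$, and take $U=U_h$ in Step~1. A vector of $W'$ that vanishes on $I_l$ is supported in $U$, and hence is zero. So each $I_l$ contains an information set $I'_l$ for $W'$. These sets are disjoint from each other and from $U_0$.

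Let $w$ be uniform in $W'$. Fourier inversion and H\"older's inequality give:
$$\Pr[\,y\perp W'\,]\le\mathbb E_w\prod_{l=1}^h\prod_{v\in I'_l}\Big|\cos\frac{2\pi w_v}p\Big|\le\Big(\frac1p\sum_{c\in\F_p}\Big|\cos\frac{2\pi c}p\Big|^h\Big)^{r'}.$$
As $p$ is odd, replacing $2\pi c/p$ by $\pi c/p$ only permutes the terms of the sum. The quantity in parentheses is thus at most
$$\frac1p+\int_{-1/2}^{1/2}(\cos\pi t)^h\,dt\le\frac1p+\int_{\R}e^{-h\pi^2t^2/2}\,dt\le\frac1p+\frac1{\sqrt h}.$$
If $p\le\sqrt h$, this is at most $2/p\le p^{-1/3}$, and the probability is at most $p^{-r/6}=q^{-m/6}$. Otherwise it is at most $2/\sqrt h\le j^{-1/20}$, and the probability is at most $j^{-r/40}\le j^{-m/40}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gen}]
Fix a constant $D\ge200$ such that Lemmas~\ref{lem:spread} and~\ref{lem:anti} hold for all $j\ge D$. For each $q$, at most $q$ pairs $(p,\alpha)$ have $\F_p(\alpha)=\F_q$.

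\emph{Step 1: Keeping all eigenspaces small.}
Let $\mathcal E_j$ be the event that $S_j$ is spreading and that, for every prime $p$, all its eigenspaces over $\Fb_p$ have dimension at most $D$. We claim that $\Pr[\mathcal E_j]\ge0.9^j$ for $D\le j\le k$. For $j=D$ this follows from Lemma~\ref{lem:spread}.

Condition on a matrix $S_j$ in $\mathcal E_j$, and let $y$ consist of the first $j$ entries of column $j+1$. Let $K$ be the $\alpha$-eigenspace of $S_j$. The $\alpha$-eigenvectors of $S_{j+1}$ with last coordinate zero lie in $K\oplus0$, so the dimension grows by at most one. If $y\not\perp K$, it does not grow. Indeed, if $(w,c)$ is an $\alpha$-eigenvector of $S_{j+1}$, then $(S_j-\alpha I)w+cy=0$, and pairing this with $K$ gives $c=0$.

Hence the bound $D$ can fail for $S_{j+1}$ only if $y\perp K$ for some eigenspace $K$ of dimension $D$. Such eigenspaces belong to exceptional pairs. By Lemmas~\ref{lem:exc} and~\ref{lem:anti}, the conditional probability of failure is at most:
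$$\sum_{q\ge3}q^{1-D/6}+j^4\cdot j^{-5}\le\frac1{20}.$$
So $\Pr[\mathcal E_{j+1}]\ge0.95\cdot0.9^j-2^{-(j+1)/4}\ge0.9^{j+1}$, which proves the claim.

\emph{Step 2: The last columns.}
Choose $C_0$ so large that $a:=C_0-D-1$ satisfies $a\ge200$ and $C_0^D\sum_{q\ge3}q^{1-a/6}\le1/4$. Let $k$ be large, put $j:=k-C_0$, and fix a matrix $S_j$ in $\mathcal E_j$. Let $y_i$ consist of the first $j$ entries of column $j+i$, for $i\in[C_0]$.

Suppose that an $\alpha$-eigenvector of $S$ over $\Fb_p$ vanishes on the last $C_0$ coordinates. Its first $j$ coordinates form a non-zero vector of $\ker(S_j-\alpha I)$ that is orthogonal to every $y_i$. Moreover, $(p,\alpha)$ is exceptional for $S_{j+2}$.

Condition on $S_{j+2}$, and fix one of its exceptional pairs, with $\F_q=\F_p(\alpha)$. Let $K_2:=\ker(S_j-\alpha I)\subseteq\F_q^j$. For $3\le i\le C_0$, let $K_i$ consist of the vectors of $K_{i-1}$ orthogonal to $y_i$. The eigenvector above can exist only if $K_{C_0}\ne0$. In that case the dimension drops at most $D-1$ times, so $y_i\perp K_{i-1}\ne0$ for at least $a$ values of $i$.

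The vectors $y_3,\dots,y_{C_0}$ are independent of each other and of $S_{j+2}$. Applying Lemma~\ref{lem:anti} to them in turn, we get:
$$\Pr[K_{C_0}\ne0]\le\binom{C_0-2}{D-1}\max\{q^{-1/6},j^{-1/40}\}^a\le C_0^D\big(q^{-a/6}+j^{-5}\big).$$
The sum over all exceptional pairs is at most $1/4+C_0^D(j+2)^4j^{-5}$. This is less than $1$ for large $k$, so a suitable choice of signs exists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Put:
$$C:=2C_0+2,\qquad B:=6\cdot2^C,\qquad N:=\lfloor n/(5\cdot2^C)\rfloor,\qquad k:=\lfloor N/10\rfloor.$$
Choose $A$ so large that $n\ge Af$ implies that $k\ge\max\{k_0,100f\}$ and that Theorem~\ref{theo:crit} applies.

\emph{Step 1: The core.}
Identify $V(F)$ with a subset of $P_k$. For distinct $u,v\in P_k$, prescribe $S_{uv}=1$ if $\{u,v\}$ is an edge of $F$, and $S_{uv}=-1$ otherwise. Complete $S$ by Proposition~\ref{prop:gen}.

Define a graph $Y_0$ on $[k]\times\{0,1\}$ as follows. For $|u-v|\ge2$ and $i\in\{0,1\}$, join $(u,i)$ to $(v,i)$ if $S_{uv}=-1$, and to $(v,1-i)$ if $S_{uv}=1$. Thus $Y_0$ is a $2$-lift of $\overline\Pi$, where $\Pi$ is the path $1,2,\dots,k$.

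Let $Y$ be the disjoint union of $Y_0$, a path on $N-2k-1$ vertices, and an isolated vertex $o$. Let $X:=\overline Y$. The maximum degree of $Y$ is at most $N/10$, and $X$ induces a copy of $F$ on $V(F)\times\{0\}$. As roots we take $o$, one end of the path, and the $2C_0$ vertices $(u,i)$ with $u>k-C_0$.

\emph{Step 2: The roots generate $L(X)$.}
Let $w$ be a vector over $\Fb_p$ that vanishes on the roots and satisfies $L(X)w=\alpha w$. By Lemma~\ref{lem:pbh}, it suffices to show that $w=0$.

The vertex $o$ is adjacent in $X$ to all other vertices, so its row gives $\sum_vw_v=0$. Hence $L(Y)w=\beta w$ with $\beta=N-\alpha$. As $w$ vanishes at an end of the path, it vanishes along the whole path.

On $Y_0$, the vector $w^+_u:=w_{(u,0)}+w_{(u,1)}$ satisfies $L(\overline\Pi)w^+=\beta w^+$, and it vanishes on the last two coordinates. So $w^+=0$ by Lemma~\ref{lem:path}. Put $w^-_u:=w_{(u,0)}=-w_{(u,1)}$. For $u<k$, the degree of $(u,0)$ in $Y_0$ is $k-3+S_{uu}$, and $w^-_k=0$. The equation $L(Y)w=\beta w$ therefore gives $Sw^-=(\beta-k+3)w^-$. Since $w^-$ vanishes on the last $C_0$ coordinates, it is zero by the choice of $S$.

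\emph{Step 3: The tails.}
Let $\ell_i:=5\cdot2^{i-1}N$ for $i<C$, and choose $\ell_C$ so that the total number of vertices is $n$. Since $n\ge5\cdot2^CN$, we have $\ell_C\ge5\cdot2^{C-1}N$. Also $n\le BN$. The resulting graph is $(C,B)$-tailed and connected, and it contains $F$ as an induced subgraph. It is DLS by Theorem~\ref{theo:crit}.
\end{proof}

\section{The number of graphs determined by their Laplacian spectrum.}\label{sec:count}

The count announced in the Introduction now follows by pigeonhole.

\begin{theo}\label{theo:count}
There is a constant $c>0$ such that, for all large $n$, at least $2^{cn^2}$ pairwise non-isomorphic connected graphs on $n$ vertices are DLS. Hence the number of DLS graphs on $n$ vertices is $2^{\Theta(n^2)}$.
\end{theo}
\begin{proof}
Let $f:=\lfloor n/A\rfloor$. There are at least $2^{\binom f2}/f!$ non-isomorphic graphs on $f$ vertices. By Theorem~\ref{theo:main}, each is an induced subgraph of a connected DLS graph on $n$ vertices. A graph on $n$ vertices has at most $2^n$ induced subgraphs. So the number of these DLS graphs is at least $2^{\binom f2-n}/f!$, which exceeds $2^{n^2/(3A^2)}$ for large $n$. The upper bound $2^{\binom n2}$ is trivial.
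\end{proof}

\begin{cor}
A class of graphs that is closed under taking induced subgraphs contains all DLS graphs if and only if it contains all graphs.
\end{cor}

\begin{rem}
The tails make up most of the vertices of our graphs, so this construction cannot bring $c$ close to the conjectured value $1/2$. The argument also uses the Laplacian in an essential way, since it is the diagonal of $L$ that turns a gap in the spectrum into a gap in the degrees in Lemma~\ref{lem:split}. We do not know whether Theorem~\ref{theo:count} holds for the adjacency matrix.
\end{rem}

\begin{thebibliography}{99}

\bibitem[Bilu and Linial(2006)]{bl}
Y.~Bilu and N.~Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica} 26, 2006.

\bibitem[Brouwer and Haemers(2012)]{bh}
A.~E. Brouwer and W.~H. Haemers. \emph{Spectra of Graphs}. Springer, 2012.

\bibitem[Costello et~al.(2006)]{ctv}
K.~P. Costello, T.~Tao and V.~Vu. Random symmetric matrices are almost surely nonsingular. \emph{Duke Math. J.} 135, 2006.

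\bibitem[van Dam and Haemers(2003)]{vdh}
E.~R. van Dam and W.~H. Haemers. Which graphs are determined by their spectrum? \emph{Linear Algebra Appl.} 373, 2003.

\bibitem[Ferber et~al.(2022)]{fjz}
A.~Ferber, V.~Jain and Y.~Zhao. On the number of Hadamard matrices via anti-concentration. \emph{Combin. Probab. Comput.} 31, 2022.

\bibitem[Gallai(1967)]{gallai}
T.~Gallai. Transitiv orientierbare Graphen. \emph{Acta Math. Acad. Sci. Hungar.} 18, 1967.

\bibitem[Godsil(2012)]{godsil}
C.~Godsil. Controllable subsets in graphs. \emph{Ann. Comb.} 16, 2012.

\bibitem[Haemers(2016)]{haemers}
W.~H. Haemers. Are almost all graphs determined by their spectrum? \emph{Not. S. Afr. Math. Soc.} 47, 2016.

\bibitem[Hal\'asz(1977)]{halasz}
G.~Hal\'asz. Estimates for the concentration function of combinatorial number theory and probability. \emph{Period. Math. Hungar.} 8, 1977.

\bibitem[Hammer and Kelmans(1996)]{hk}
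P.~L. Hammer and A.~K. Kelmans. Laplacian spectra and spanning trees of threshold graphs. \emph{Discrete Appl. Math.} 65, 1996.

\bibitem[Iriarte(2015)]{iriarte}
B.~Iriarte. Largest eigenvalue of the Laplacian matrix. arXiv:1502.04207, 2015.

\bibitem[Koval and Kwan(2024)]{kk}
I.~Koval and M.~Kwan. Exponentially many graphs are determined by their spectrum. \emph{Q. J. Math.} 75, 2024.

\bibitem[Nguyen and Wood(2022)]{nw}
H.~H. Nguyen and M.~M. Wood. Random integral matrices: universality of surjectivity and the cokernel. \emph{Invent. Math.} 228, 2022.

\bibitem[Odlyzko(1988)]{odlyzko}
A.~M. Odlyzko. On subspaces spanned by random selections of $\pm1$ vectors. \emph{J. Combin. Theory Ser. A} 47, 1988.

\bibitem[Wang and Xu(2006)]{wx}
W.~Wang and C.-X. Xu. A sufficient condition for a family of graphs being determined by their generalized spectra. \emph{European J. Combin.} 27, 2006.

\end{thebibliography}

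\end{document}
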